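# On the instability of blow-up for the Landau–Lifshitz–Gilbert equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Landau–Lifshitz–Gilbert equation on a disk, for equivariant data of arbitrary energy. On the basis of formal asymptotics and computations, van den Berg and Williams predicted that blow-up has codimension one. We prove this prediction for all sufficiently large damping constants and for the harmonic map heat flow. An open and dense set of data gives global smooth solutions, and these converge to a harmonic map. The remaining data form a set of codimension at least one, which meets every loop of data of nonzero degree. For arbitrary positive damping, we prove the same codimension bound for all blow-up at a polynomial rate, and we show that any other blow-up would be at least as fast as $\exp((T-t)^{-\gamma})$. The proofs use neither a maximum principle nor closeness to a known solution.

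## 1. Introduction

Simulations of the two-dimensional Landau–Lifshitz–Gilbert equation (LLG) often show a bubble of magnetization that shrinks to the mesh-size and disappears; see [2]. Baňas, Page, Praetorius & Rochat [1] observed that the time of this event drifts under mesh refinement. They asked whether the computed blow-up belongs to the equation at all. Recent adaptive computations of Dörfler & Karch [8] support their doubt: on the same benchmark, the well-resolved solution stays smooth.

Singular solutions do exist. For the harmonic map heat flow, which is the limit of infinite damping, they go back to Chang, Ding & Ye [5]. Their rates were predicted in [3] and realized by Raphaël & Schweyer [18, 19]. For LLG, singular solutions are constructed in [22, 23]. The question behind the numerical observations is therefore whether blow-up survives a perturbation of the data.

Van den Berg & Williams [4] argued that it does not. In their picture, a perturbed bubble stops shrinking, rotates, and expands again, so that blow-up has codimension one. The same instability was conjectured for the heat flow in [16, 18]. The rigorous results known to us go in the other direction. A degree argument in [4] produces blow-up, in finite or infinite time, in certain one-parameter families. Dávila, del Pino & Wei [7] show that the blow-up they construct persists on a hypersurface of data. Neither result decides whether there is an open set of data that blow up.

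We study this question in the equivariant setting of [4], without restriction on the energy. The results, stated in Theorem 6, are the following.

- For large damping and for the harmonic map heat flow, generic data give global smooth solutions, and blow-up has codimension exactly one. In particular, the blow-up of [5], which is stable among corotational maps, is destroyed by arbitrarily small equivariant perturbations.
- For every positive damping, the data that blow up at a polynomial rate form a set of codimension at least one.
- For every positive damping, a solution either converges smoothly or concentrates exactly one bubble in finite time. In the latter case, the rate is $(T-t)^{-k+o(1)}$ with an integer $k\ge1$, or it is at least stretched exponential. We exclude the second possibility only for large damping.

Several tools come from earlier work. The frame variables are the generalized Hasimoto variables used in [11]. For the corotational heat flow, bubble trees were excluded by van der Hout [13] and T. Kim [14]; we need a different argument, since our bubbles can rotate. The idea that small antiholomorphic energy yields subcritical bounds is taken from Song & Waldron [20]. Convex Carleman weights for the Hermite operator appear in [15]. Taylor-subtracted kernels and invariant cones are classical devices in unique continuation and in invariant manifold theory, respectively.

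**Outline.** Section 2 formulates the problem and the notion of codimension (Definition 1). Section 3 collects cited facts and basic identities. Section 4 excludes bubble trees and reduces the equation near a singularity to a heat equation with a small absorbing hole. Section 5 states and proves the main result.

## 2. Model Problem

Let $\mathbb D$ be the unit disk. The exchange-only LLG equation with damping $\alpha>0$ is $m_t-\alpha\, m\times m_t=-m\times\Delta m$ for $m:\mathbb D\times[0,T)\to\mathbb S^2$. After a linear change of time, it reads
$$
m_t=A(\Delta m+|\nabla m|^2m)+B\,m\times\Delta m,\qquad z:=A+iB=\frac{\alpha-i}{\sqrt{1+\alpha^2}}. \tag{2.1}
$$
We include the harmonic map heat flow as the case $\alpha=\infty$, $z=1$.

Let $R_\vartheta$ be the rotation by $\vartheta$ about the axis $\mathbf e_3$. As in [4], we consider equivariant solutions
$$
m(re^{i\vartheta},t)=R_\vartheta v(r,t),\qquad v(0,t)=\mathbf e_3,\qquad v(1,t)=b, \tag{2.2}
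$$
where $b\in\mathbb S^2\setminus\{-\mathbf e_3\}$ is fixed. The curve $v(\cdot,t)$ need not lie on a great circle. For $b=-\mathbf e_3$, the class (2.2) contains no equilibrium.

Write $v=(v_1,v_2,h)$ and let $f=(v_1-iv_2)/(1-h)$ be the stereographic coordinate. We denote by $m_*$ the harmonic map given by $f=f(b)/r$, with $m_*\equiv\mathbf e_3$ if $b=\mathbf e_3$.

The initial data range over the separable Hilbert manifold $\mathcal X$ of all $m^0\in H^3(\mathbb D;\mathbb S^2)$ of the form (2.2). Charts are given by $\xi\mapsto(m^0+\xi)/|m^0+\xi|$, where $\xi$ is an equivariant $H^3$ tangent field that vanishes on $\partial\mathbb D$. The maximal time of smooth existence is $T=T(m^0)$.

**Definition 1.** A subset of $\mathcal X$ has *codimension at least one* if it is covered by countably many sets which, in some chart, have the form
$$
\{\xi+g(\xi,t):\ \xi\in\mathcal Y,\ t\in[0,1]\}.
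$$
Here the model space is a topological direct sum $\mathcal Y\oplus\mathcal Z$ with $\dim\mathcal Z=2$, and $g:\mathcal Y\times[0,1]\to\mathcal Z$ is Lipschitz continuous.

Each covering set is closed in its chart and meets every plane $\xi+\mathcal Z$ in a rectifiable curve. A set of codimension at least one is therefore meagre.

## 3. Preliminaries

Radial functions are regarded as functions on $\mathbb R^2$, and their norms are taken with respect to $r\,dr$. Unless stated otherwise, constants hidden in $\lesssim$ and $\approx$ may depend on the solution, but not on $r$ or $t$. We use the following known facts.

- **(F1)** By maximal regularity for quasilinear parabolic systems [17], each $m^0\in\mathcal X$ generates a unique maximal solution in $C([0,T);C^1)\cap L^6_{\rm loc}([0,T);W^{2,6})$. It is smooth for $t>0$, and $T$ is lower semicontinuous. The map $(m^0,t)\mapsto m(t)\in C^1(\overline{\mathbb D})$ is continuous, and continuously differentiable for $t>0$.
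- **(F2)** If the energy of a smooth solution in $B_\varrho(x)\cap\mathbb D$ stays below a small constant during $(t-\varrho^2,t)$, then $|\nabla^km|\le C_k\varrho^{-k}$ on the cylinder of half the size [10, 12].
- **(F3)** Smooth solutions are real analytic in space in the interior [9].
- **(F4)** On radial functions in $L^2(\mathbb R^2)$, the operator $\mathcal H_z=-z\Delta+\bar z y^2/16$ is sectorial with compact resolvent. Its eigenvalues $n+\frac12$, $n\ge0$, are algebraically simple. The eigenfunctions are $\phi_n=L_n(y^2/4z)e^{-y^2/8z}$, where $L_n$ is the Laguerre polynomial. This is the complex harmonic oscillator; cf. [6].

By symmetry, a ball of radius $cr$ at distance $r$ from the origin carries at most a fraction $O(c)$ of the energy. Hence (F2) gives, for $t$ bounded away from $0$,
$$
|\partial_r^k\partial_t^jv|\lesssim r^{-k-2j}. \tag{3.1}
$$

Choose a unit tangent field $\mathbf e$ along $v$ that is parallel in $r$. We identify tangent vectors with complex numbers through the frame $(\mathbf e,v\times\mathbf e)$. Let $q$, $U$ and $\Theta$ represent $v_r$, $\mathbf e_3-hv$ and the tension $\Delta m+|\nabla m|^2m$. Then $v_t$ is represented by $z\Theta$, and
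$$
U_r=-hq,\qquad h_r=\operatorname{Re}(q\bar U),\qquad |U|^2=1-h^2,\qquad \Theta=q_r+\frac qr+\frac{hU}{r^2}.
$$
The covariant time derivative is $\partial_t+iS$, where $S$ is real and $|S_r|\le|q||\Theta|$. By rotating the frame, we can make $S$ vanish along any prescribed curve $r=r(t)$. We set
$$
\psi=q+U/r,\qquad I(r,t)=\|\psi(t)\|_{L^2(0,r)},\qquad D(r,t)=\|\Theta(t)\|_{L^2(0,r)} .
$$
With $V_0=2(1+h)/r^2\ge|U|^2/r^2$, the identities above give
$$
\Theta=\psi_r+\frac{1+h}r\psi,\qquad \frac1{4\pi}\int_{B_r}|\nabla m|^2dx=\frac12I(r)^2+1-h(r), \tag{3.2}
$$
$$
\psi_t+iS\psi=z\Big(\Theta_r-\frac hr\Theta\Big)=z\Big(\Delta\psi-V_0\psi+\frac{\operatorname{Re}(\psi\bar U)}r\psi\Big). \tag{3.3}
$$
The energy law shows that $I(1,t)$ is nonincreasing and $\int_0^TD(1,t)^2dt<\infty$. For a cutoff $\eta(r)$, equation (3.3) yields
$$
\Big|\frac d{dt}\|\eta\psi\|^2\Big|\lesssim D(1)^2+\|\eta_r\|_\infty D(1)I(1). \tag{3.4}
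$$

If $S$ vanishes at a fixed radius $r$, the coefficients in (3.3) are $O(r^{-2})$ near that radius. Linear interior estimates then give, for $\varrho\le r/2$, the frame-independent bound
$$
\varrho|\psi(r,t)|+\varrho^2|\Theta(r,t)|\lesssim\sup_{t-\varrho^2\le t'\le t}I(2r,t'). \tag{3.5}
$$

We also use the variables
$$
P=rf,\qquad \sigma=P_r/r,\qquad \Lambda^2=r^2+|P|^2 .
$$
A bubble corresponds to a constant $P$, whose modulus is its scale and whose argument is its angle of rotation. One has
$$
\sigma=\tfrac12(1+|f|^2)e^{i\beta}\psi, \tag{3.6}
$$
where the real phase $\beta$ satisfies $|\beta_r|\le2|f||f_r|$ and $|\beta_t-S|\le2|f||f_t|$. Equation (2.1) becomes
$$
P_t=z\Big(P_{rr}+\Big(\frac3r-\frac{4r}{\Lambda^2}\Big)P_r-\frac{2\bar P}{\Lambda^2}P_r^2\Big). \tag{3.7}
$$

Let $\lambda(t)$ be the first zero of $h(\cdot,t)$, with $\lambda=\infty$ if there is none. Thus $|P(\lambda)|=\lambda$. Fix a smooth function $G$ on $\mathbb S^2$ that equals $f$ where $|f|\le\frac12$ and vanishes where $|f|\ge1$.

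**Lemma 2.** *There is $\varepsilon_0>0$ such that $I(R)\le\varepsilon_0$ implies, with absolute constants,*
$$
|P(r)-P(\lambda)|\lesssim rI(r)\quad\text{and}\quad|f(r)|\le2\qquad(\lambda\le r\le R), \tag{3.8}
$$
$$
|\psi(r)|\lesssim\min\Big\{D(r)\sqrt{\log(2+r/\lambda)},\ |\psi(R)|+D(R)\sqrt{\log(2R/r)}\Big\}\qquad(r\le R). \tag{3.9}
$$
*If moreover $4\lambda\le R$, then*
$$
\Big|\frac d{dt}\int_0^RG(v)\,dr-z\sigma(R)\Big|\lesssim D(R)+R\big(|\psi(R)|+D(R)\big)^2. \tag{3.10}
$$

*Proof.* As long as $|f|\le2$, we have $|P_r|\lesssim r|\psi|$. The Cauchy–Schwarz inequality and a continuity argument give (3.8).

Let $k>0$ solve $k_r=(1+h)k/r$, so that $(k\psi)_r=k\Theta$. For $r'\le r$ we have
$$
k(r')/k(r)\le\min\{1,\,r'/\min(r,\lambda)\}.
$$
Integration from $0$ gives the first bound in (3.9), and also the second if $r\le\lambda$. On $[\lambda,R]$ we have $1+h\lesssim|U|^2$, so $k(R)/k(\lambda)\lesssim1$ by (3.2). Integration from $R$ gives the second bound there.

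For (3.10), the interval $(0,\lambda)$ contributes nothing. The interval $(\lambda,4\lambda)$ contributes $O(D(R))$, and $|\sigma(4\lambda)|\lesssim D(R)$. On $(4\lambda,R)$ we have $G(v)=f$, and (3.7)–(3.8) give
$$
|f_t-z\sigma_r|\lesssim|\psi|^2+|f|^2|\psi|/r\lesssim|\psi|^2+I(r)|\psi|/r+\lambda^2|\psi|/r^3 .
$$
We integrate, using the second bound of (3.9) for the first two terms and the first bound for the last. ∎

## 4. Reduction to one bubble

Estimate (3.10) says that a concentrated bubble is driven by the value of $\psi$ just outside it. The next lemma uses this to prevent a second bubble from surrounding the first.

**Lemma 3.** *Let $t_j\to T$ and $0<r_j\le\frac12$, with $r_j\to0$ if $T<\infty$. If $I(r_j,t_j)\le\varepsilon_0/2$, then $I(r_j,t_j)\to0$.*

*Proof.* Consider $v^j(r,t)=v(r_jr,t_j+r_j^2t)$ for $-1\le t\le0$. The dissipation on this interval tends to zero. By (3.4), $I^j(\frac12,t)\le\varepsilon_0$ for large $j$. By (3.1), a subsequence converges smoothly away from $r=0$ to a stationary map $v^\infty$ of finite energy. It satisfies $\psi^\infty_r=-(1+h^\infty)\psi^\infty/r$, and finite energy implies $h^\infty(0+)=\pm1$.

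If $h^\infty(0+)=1$, a nonzero $\psi^\infty$ would not be square integrable.

If $h^\infty(0+)=-1$, then $(1+h^\infty)/r$ is integrable. Hence $|\psi^\infty|$ has a finite limit at $0$, which is positive unless $\psi^\infty\equiv0$. In this case $\lambda^j\to0$ uniformly in $t$. Integrating (3.10) over $[-1,0]$ and passing to the limit gives $|\psi^\infty(R)|\lesssim R|\psi^\infty(R)|^2$. We let $R\to0$.

In both cases $\psi^\infty\equiv0$. Now (3.9) gives $\int_{-1}^0I^j(\frac12,t)^2dt\to0$, and (3.4) gives $I^j(\frac14,0)\to0$. On $[\frac14,1]$ the convergence is smooth. ∎

Let $\mathcal G$ be the set of data with $T=\infty$. A loop $(m^0_\xi)_{\xi\in\mathbb S^1}$ in $\mathcal X$ defines a map $(r,\xi)\mapsto v^0_\xi(r)$, which by (2.2) descends to a map between spheres. Its degree is called the degree of the loop. Loops of degree one exist [4, Section 2].

**Proposition 4.**

(i) *If $T<\infty$, then $\lim_{r\to0}\limsup_{t\to T}I(r,t)=0$, $v(0+,T)=-\mathbf e_3$ and $\lambda(t)\to0$. The energy $\frac12\int|\nabla m|^2$ drops by exactly $4\pi$ at time $T$.*

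(ii) *If $T=\infty$, then $m(t)\to m_*$ smoothly. The set $\mathcal G$ is open and contains no loop of nonzero degree.*

*Proof.* (i) If the first claim failed, there would be $t_j\to T$ and $r_j\to0$ with $I(r_j,t_j)$ equal to a fixed small positive number. This contradicts Lemma 3.

By (3.1), $v(\cdot,T)$ exists on $(0,1]$. It has finite energy, so $h(0+,T)=\pm1$. For the sign $+$, (3.2) and (F2) would allow us to continue the solution beyond $T$. Thus the sign is $-$, and the other claims follow from this and (3.2).

(ii) Lemma 3 gives $I(\frac12,t)\to0$. Any limit of time translates has $\Theta=0$ on $(0,1]$ and $\psi=0$ on $(0,\frac12)$. Hence $\psi\equiv0$, and the limit is $m_*$. By (3.2), no energy concentrates at the origin, and (F2) gives smooth convergence.

Conversely, suppose that a solution satisfies $I(1,t)<\varepsilon_1$ at some time, where $\varepsilon_1$ is small depending on $b$. This inequality persists. By (3.8), either $\lambda=\infty$, or $|P-f(b)|\le|f(b)|/2$ on $[\lambda,1]$. So $v$ omits $-\mathbf e_3$, $\lambda$ is bounded below, and $T=\infty$ by (i). This proves that $\mathcal G$ is open.

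By compactness, all members of a loop in $\mathcal G$ satisfy $I(1,t)<\varepsilon_1$ at a common time. As in [4], the flow is then a homotopy to a map of degree zero. ∎

From now on $T<\infty$, the time $t$ is close to $T$, and
$$
\tau=T-t,\qquad\rho=\sqrt\tau,\qquad s=-\log\tau,\qquad J(t)=[t,\,T-\tau/e].
$$
We normalize the frame by $S(\rho,t)=0$. We fix $\delta>0$ so small that $I(2\delta,t)$ is as small as needed, and a cutoff $\zeta(r)$ with $\zeta=1$ on $[0,\delta/2]$ and $\zeta=0$ on $[\delta,\infty)$.

**Lemma 5.** *There is $\kappa\in(0,1)$ such that, for $r\le\delta$,*
$$
I(r,t)+r|\psi|+r^2|\Theta|\lesssim r^\kappa,\qquad \lambda(t)\lesssim\rho\sup_{T-2\tau\le t'<T}I(2\rho,t')\lesssim\rho^{1+\kappa}. \tag{4.1}
$$
*Moreover, $\psi_t=z(\Delta-V)\psi+W\psi$, where*
$$
0\le V\le\frac{8\lambda^2}{r^4},\qquad |W|\lesssim\frac{|\psi|}r+\frac{I(r)^2}{r^2}+\Big|\int_\rho^r|\Theta|\frac{dr'}{r'}\Big|\lesssim r^{\kappa-2}+\rho^{\kappa-2}. \tag{4.2}
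$$

*Proof.* Let $p=2+A/2$ and $\varphi=\zeta\psi$, and test the equation for $\varphi$ with $|\varphi|^{p-2}\bar\varphi$. The term containing $S$ drops out, and the cutoff terms are bounded by (3.1). Since $|\psi||U|/r\le AV_0+C|\psi|^2$, we obtain
$$
\frac d{dt}\|\varphi\|_p^p+c\,\big\|\nabla|\varphi|^{p/2}\big\|_2^2\le C_A\|\varphi\|_{p+2}^{p+2}+C\le C_A\|\varphi\|_2^2\,\big\|\nabla|\varphi|^{p/2}\big\|_2^2+C .
$$
The gradient term is absorbed because $\|\varphi\|_2$ is small. Thus $I(r,t)\lesssim r^\kappa$ with $\kappa=1-2/p$, and (3.5) gives the pointwise bounds.

Let $\bar I$ be the supremum in (4.1). By (3.8) and $\lambda(t')\to0$, we have $|f(\rho,T)|\lesssim\bar I$. By (3.5), $|v(\rho,t)-v(\rho,T)|\lesssim\bar I$. Hence $|f(\rho,t)|\lesssim\bar I$ and $\lambda<\rho$. Then (3.8) gives $\lambda\lesssim\rho\bar I$.

Finally, put $V=\min\{V_0,8\lambda^2/r^4\}$. By (3.8), $0\le V_0-V\lesssim I(r)^2/r^2$. Together with (3.3), this proves (4.2). ∎

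## 5. Main Theorem

**Theorem 6.** *Let $0<\alpha\le\infty$ and $b\ne-\mathbf e_3$.*

**(a)** *There is $\gamma=\gamma(\alpha)>0$ such that $\mathcal X$ is the disjoint union of the following three sets.*

- *The open set $\mathcal G$, on which $T=\infty$ and $m(t)\to m_*$ smoothly.*
- *The set $\mathcal B_{\rm pol}$, on which $T<\infty$ and $\|\nabla m(t)\|_\infty=(T-t)^{-k+o(1)}$ for an integer $k\ge1$.*
- *The set $\mathcal B_{\exp}$, on which $T<\infty$ and $\|\nabla m(t)\|_\infty\ge\exp((T-t)^{-\gamma})$ for $t$ near $T$.*

*Every loop of nonzero degree contains a datum with $T<\infty$.*

**(b)** *The set $\mathcal B_{\rm pol}$ has codimension at least one.*

**(c)** *There is an absolute constant $\alpha_0<\infty$ such that $\mathcal B_{\exp}=\emptyset$ for $\alpha_0\le\alpha\le\infty$. For these $\alpha$, the set of all blow-up data has codimension at least one, and $\mathcal G$ is open and dense.*

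The argument has three parts.

(i) Either $\psi$ vanishes to infinite order at the singular point, or it has a polynomial profile that determines $\lambda$.

(ii) Vanishing to infinite order forces a stretched exponential rate, which is impossible for large damping.

(iii) If two nearby solutions differ mainly in the complex bubble parameter, they cannot both blow up at the same time with the same polynomial rate.

For the first part we use the self-similar variable $y=r/\rho$ and set
$$
w(y,s)=e^{-y^2/8z}(\zeta\psi)(\rho y,t).
$$
Write $\|w\|$ for the norm in $L^2(y\,dy)$ and $\|w\|_1^2=\langle\mathcal H_1w,w\rangle$. Lemma 5 gives
$$
w_s+(\mathcal H_z-\tfrac12)w=\tau(W-zV)w+F_0,\qquad\|F_0\|\le\exp(-2c_*e^s), \tag{5.1}
$$
with some $c_*>0$, where $F_0$ comes from the cutoff. Moreover,
$$
\int\tau|W||w|^2\lesssim\tau^{\kappa/2}\|w\|_1^2,\qquad0\le\tau V\lesssim\tau^\kappa y^{-4}. \tag{5.2}
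$$
We call the solution *flat* if $\|w(s)\|=O(e^{-Ks})$ for every $K$.

**Lemma 7.** *If the solution is not flat, there are an integer $n\ge0$ and numbers $a(t)\ne0$ with the following properties as $t\to T$. The functions $s'\mapsto w(s+s')/a(t)$ converge to $e^{-ns'}\phi_n$ in $C([0,1];L^2)$, and in $L^2(0,1)$ with respect to $\|\cdot\|_1$. In addition,*
$$
\int_s^{s+1}\!\!\int\tau V|w|^2=o(|a(t)|^2),\qquad\sup_{t'\in J(t)}\Big|\frac{a(t')}{a(t)}-\Big(\frac{\tau'}\tau\Big)^n\Big|\to0,\qquad|a(t)|=\tau^{n+o(1)} .
$$

*Proof.* Put $\varsigma(s)=\exp(-c_*e^s)$. For any sequence $s_j\to\infty$, consider
$$
w_j=\frac{w(s_j+\cdot)}{\|w(s_j)\|+\varsigma(s_j)}.
$$
Since $V\ge0$, the energy identity for (5.1) bounds $\sup\|w_j\|$ and $\int\|w_j\|_1^2$ on bounded intervals.

By (5.2), weak limits solve $w_s+(\mathcal H_z-\frac12)w=0$ against test functions that vanish near $y=0$. In two dimensions, these test functions are dense in the form domain. So a subsequence converges, weakly at each time, to the free evolution of the weak limit of $w_j(0)$.

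The Aubin–Lions lemma applies away from $y=0$, and the bound on $\|w_j\|_1$ controls the mass near $0$ and $\infty$. This gives strong convergence in $L^2$ at almost every time. We compare the energy identities of $w_j$ and of the limit, starting at such a time. By weak lower semicontinuity, the convergence is strong in both asserted norms on compact intervals of positive times. The integral of $\tau V|w_j|^2$ tends to zero there.

Let $\mathcal S=\exp(\frac12-\mathcal H_z)$, which is compact. We have shown that $x_j=(w(j),\varsigma(j))$ satisfies
$$
x_{j+1}=(\mathcal S\oplus0)x_j+o(\|x_j\|).
$$
Fix $n$ and split $x_j$ into its spectral component for $\{1,e^{-1},\dots,e^{-n}\}$ and the rest. In an adapted norm, their sizes $b_j$ and $c_j$ obey
$$
b_{j+1}\ge e^{-n}b_j-o(b_j+c_j),\qquad c_{j+1}\le e^{-n-1/2}c_j+o(b_j+c_j).
$$
Hence $c_j/b_j$ tends to $0$ or to $\infty$. If it tends to $\infty$ for every $n$, the solution is flat. Otherwise take the least $n$ for which it tends to $0$. Then $x_j/\|x_j\|$ approaches $\mathbb C\phi_n\times\{0\}$. We define $a(t)$ as the $\phi_n$-coordinate of $w(s)$, and all claims follow from the convergence proved above. ∎

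We translate Lemma 7 back to the original variables. By (3.2), $|\Theta|^2\lesssim|\psi_r|^2+V_0|\psi|^2$. So for each fixed $\eta\in(0,1]$, with constants depending only on $n$ and $A$,
$$
\sup_{J(t)}I(\eta\rho,\cdot)\lesssim(\eta+o(1))\rho|a|,\qquad\int_{J(t)}D(\eta\rho,\cdot)^2\lesssim(\eta^4+o(1))\tau|a|^2. \tag{5.3}
$$
For $r\approx\rho$ we have $|\beta_r|\lesssim\rho^{\kappa-1}$ and $|\beta_t|\lesssim\rho^{\kappa-2}$. Thus $\beta$ converges there to a constant, which we normalize to $0$. Interior estimates then give
$$
\sigma(\rho y,t)=\tfrac12a(t)\big(L_n(y^2/4z)+o(1)\big)\quad\text{locally uniformly in }y>0. \tag{5.4}
$$

**Lemma 8.** *If the solution is not flat, then*
$$
\tau|a|=\big((n+1)(2n+1)+o(1)\big)s\lambda,\qquad\|\nabla m(t)\|_\infty\approx\lambda^{-1}=\tau^{-n-1+o(1)}. \tag{5.5}
$$
*Moreover, $h_r(\lambda)<0$, and on $(0,\lambda]$ we have $|P|=(1+o(1))\lambda$ and $|P_r|/r+|P_t|\lesssim\lambda^{\kappa/2-1}$.*

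*Proof.* Let $Q(t)=P(\lambda,t)\log(\rho/\lambda)$. Then $\lambda=o(|Q|)$ and $|Q|\le\rho$. By (3.8),
$$
\int_0^RG(v)\,dr=P(\lambda)\log(R/\lambda)+O(\lambda+RI(R)).
$$
We integrate (3.10) over $J(t)=[t,t']$ with $R=\eta\rho$, use (5.3)–(5.4), and let $\eta\to0$ slowly. This gives
$$
Q(t)=(1+o(1))Q(t')-\Big(\frac z2+o(1)\Big)\int_{J(t)}a .
$$
Both $\rho$ and $\tau|a|$ decay geometrically from one interval to the next. We may therefore iterate towards $T$, and find
$$
Q=-\Big(\frac z{2(n+1)}+o(1)\Big)\tau a.
$$
It follows that $\lambda=\tau^{n+1+o(1)}$ and $\log(\rho/\lambda)=(n+\frac12+o(1))s$. This proves the first relation in (5.5).

In particular, $\lambda(t')/\lambda(t)\to1$ for $|t'-t|\lesssim\lambda^2$. Rescale the solution by $\lambda(t)$. By (3.1) and (4.1), every limit away from the origin is a bubble with $|P|\equiv1$. By (3.2) and (F2), the convergence is smooth at the origin as well.

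Since $1/P=(v_1+iv_2)/(r(1+h))$, the rescaled $P$ is even and bounded in every $C^k[0,2]$. The rescaled $rP_r$ is $O(\lambda^\kappa)$ in $L^2$ by (4.1). Interpolation shows that the rescaled $P_r/r$ is $O(\lambda^{\kappa/2})$ in $C^1$. Together with (3.7) and (3.1), this gives the remaining claims. ∎

We turn to flat solutions. The potential $V$ is large, but it lives on a set of small capacity. To exploit this, let $L=s$ or $L=s^3$ and put
$$
\chi=\chi_0\big(L^{-1}\log(1/y)\big),
$$
where $\chi_0=1$ on $(-\infty,1]$ and $\chi_0=0$ on $[2,\infty)$. If $\lambda\le\rho e^{-5L}$, then
$$
\chi=1\ \text{ for }y\ge e^{-L},\qquad\|\nabla\chi\|_{L^2}\lesssim L^{-1/2},\qquad\tau|\chi_t|+|\chi_s|\lesssim1,\qquad\tau V\chi\lesssim e^{-2L}. \tag{5.6}
$$

**Lemma 9.** *There is $\gamma\in(0,1)$, depending only on a lower bound for $A$, such that every flat solution satisfies $\|w\|+\lambda\le\exp(-\tau^{-\gamma})$ for $t$ near $T$.*

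*Proof.* For integers $N\ge1$, let
$$
d=\tau+r^2/N,\qquad M_N=1+\sup_{r,t}I(r,t)/d^N .
$$
We derive a recursion for $M_N$. In this proof $C$ depends only on a lower bound for $A$. We take $N$ large, so that $C^N$ absorbs powers of $N$ and constants depending on the solution.

*Step 1: $M_N$ is finite.* For small $R$ and $\tau\le R^2$, test the equation for $\zeta\psi$ with the weight $\exp(-Ar^2/(R^2+3\tau))$. The time derivative of the weight and the dissipation absorb the cross term and the singular part of $W$. This gives
$$
I(R,t)\lesssim R\,\|w(-2\log R)\|+e^{-c/R^2}.
$$
For $\tau\ge R^2$ we have $I(R,t)\lesssim\rho\|w(s)\|$. Thus $M_N<\infty$, and (4.1) yields
$$
\|w\|+\lambda\le C^NM_N\tau^{N-1/2},\qquad\lambda\le C^NM_N\tau^N. \tag{5.7}
$$

*Step 2: sources.* Let $j\in\{1,3\}$ and $L=s^j$, and assume $\lambda\le\rho e^{-5L}$ near $T$. Let $N$ be even, and put
$$
N'=N/2+1,\qquad s_N=(\log N)^{3/j},\qquad R=c_0\rho/\sqrt N,\qquad\mathfrak M=M_{N'}^2+e^{2Ns_N},
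$$
where $c_0$ is small depending on $A$.

For $r\ge R$ we have $r^{-2}\le CN/d$. We use (3.5) with $\varrho=r/(2\sqrt N)$, together with (4.2) and (5.7). For $R\le r\le\delta$ and $s\ge s_N$, this gives
$$
|\psi|+V+|W|\le C^NM_{N'}d^{N'-1}.
$$

Let $\theta(s)$ be a cutoff that rises from $0$ to $1$ on $[s_N,s_N+1]$. The function $\varphi=\theta\chi\zeta\psi$ solves $\varphi_t-z\Delta\varphi=g_0+\operatorname{div}g_1+g_2$, where
$$
g_0=\theta\big(\chi_t\psi-z\nabla\chi\cdot\nabla\psi+1_{r\le R}\,\chi(W-zV)\psi\big),\qquad g_1=-z\theta\psi\nabla\chi .
$$
The remainder $g_2$ consists of the potential terms on $r>R$ and of the terms with derivatives of $\theta$ and $\zeta$. Hence
$$
|g_2|\le C^N\mathfrak M\,d^N. \tag{5.8}
$$

Let $\eta$ be a cutoff in $r/R$ that equals $1$ for $r\le2R$ and $0$ for $r\ge3R$. Set $\mathfrak e(t)=\|\nabla(\eta\theta\psi)\|_{L^2}$. The sources $g_0$ and $g_1$ are supported in $r\le R$. By (4.2), (5.6) and Sobolev's inequality on $B_{3R}$,
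$$
\|g_0\|_{L^1}+R^{-1}\|g_1\|_{L^1}\lesssim\big(L^{-1/2}+\tau^{\kappa/2}+Ne^{-L/2}\big)\mathfrak e\lesssim(\log N)^{-3/2}\,\mathfrak e. \tag{5.9}
$$

Write $[u]^2=\int\tau^{-2N}u(t)^2dt$ and $\mathfrak a(t)=\sup_{2R\le r\le3R}|\varphi|$. Flatness gives $[\mathfrak a]<\infty$. The local energy inequality reads
$$
\frac d{dt}\|\eta\theta\psi\|^2+A\mathfrak e^2\le C\mathfrak a^2+2|\theta_t|\,\|\eta\psi\|^2.
$$
We multiply by $\tau^{-2N}$. By Poincaré's inequality, $N\tau^{-1}\|\eta\theta\psi\|^2\lesssim c_0^2\mathfrak e^2$ with an absolute constant, so the derivative of the weight is absorbed. Therefore
$$
\sup_t\tau^{-N}\|\eta\theta\psi\|+[\mathfrak e]\le C[\mathfrak a]+C^N\mathfrak M. \tag{5.10}
$$

*Step 3: the kernel.* Let $\mathsf K$ be the angular average of the kernel of $e^{z(\tau'-\tau)\Delta}$, extended by zero for $\tau'\le\tau$. For $\tau'>\tau$, the Hille–Hardy formula [21, Section 5.1] states that $\mathsf K=\sum_{n\ge0}p_n(r,\tau)k_n(r',\tau')$, where
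$$
p_n=\tau^nL_n\Big(\frac{r^2}{4z\tau}\Big),\qquad k_n=\frac1{4\pi z\,\tau'^{\,n+1}}L_n\Big(\frac{r'^2}{4z\tau'}\Big)e^{-r'^2/4z\tau'} .
$$
It holds for complex $z$ because $|L_n(x)|\le e^{2\sqrt{n|x|}}$.

Each $k_n$ solves the transposed equation, and $\int\varphi k_n\to0$ as $t\to T$ by flatness. So the total source has zero space-time integral against every $k_n$. In Duhamel's formula for $\varphi$, we may therefore replace $\mathsf K$ by
$$
\mathsf K^N=\mathsf K-\sum_{n<N}p_nk_n .
$$

Write $d'=\tau'+r'^2/N$. The power series of $L_n$, the bound above, and Gaussian moments give
$$
|p_n|\le2^ne^Nd^n,\qquad\int|k_n|\,d'^N\le C^{n+N}\tau'^{\,N-n},\qquad\int|\mathsf K|\,d'^N\le C^N(\tau'+r^2/N)^N ,
$$
where the integrals are over space. Fix a large constant $K_0=K_0(A)$. For $\tau'\le K_0d$, we estimate $\mathsf K$ and the finite sum separately. For $\tau'>K_0d$, we use $\mathsf K^N=\sum_{n\ge N}p_nk_n$, which converges geometrically. By (5.8), the source $g_2$ contributes at most $C^N\mathfrak Md^N$ to $|\varphi|$.

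For $g_0$ and $g_1$ we need a bound without exponential loss. Let $2R(\tau)\le r\le3R(\tau)$ and $r'\le R(\tau')$. All Laguerre polynomials are now evaluated at points of size $O(1/N)$. With $x=\tau/\tau'$,
$$
\tau'\big(|\mathsf K^N|+R(\tau')|\partial_{r'}\mathsf K^N|\big)\le C\begin{cases}\sum_{n<N}x^n,&\tau'\le\tau,\\ N,&\tau<\tau'<(1+\frac1N)\tau,\\ \sum_{n\ge N}x^ne^{C\sqrt{n/N}},&\tau'\ge(1+\frac1N)\tau.\end{cases}
$$
In the middle case we used $r-r'\ge R/2$. The integral of the right-hand side against $x^{1/2-N}dx/x$ is $O(\log N)$. Young's inequality on the multiplicative group and (5.9) give
$$
[\mathfrak a]\lesssim(\log N)^{-1/2}[\mathfrak e]+C^N\mathfrak M .
$$
For large $N$, the left-hand side of (5.10) is thus at most $C^N\mathfrak M$.

*Step 4: the recursion.* For arbitrary $r\ge2R(\tau)$ and $r'\le R(\tau')$, we have
$$
|\mathsf K|+R(\tau')|\partial_{r'}\mathsf K|\le CN/\tau',\qquad|k_n|+R(\tau')|\partial_{r'}k_n|\le C^{n+1}\tau'^{-n-1}.
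$$
Splitting again at $\tau'=K_0d$ and using the bound on $[\mathfrak e]$, we obtain $|\varphi|\le C^N\mathfrak Md^{N-1/2}$ for $r\ge2R$. The region $r\le2R$ is covered by (5.10). If $s\le s_N+1$ or $r\ge\delta/2$, the energy bound on $I$ suffices. Altogether,
$$
M_{N-1}\le C^N\big(M_{N/2+1}^2+e^{2Ns_N}\big).
$$
The numbers $x_i=2^{-i}\log M_{2^i+3}$ therefore satisfy $x_{i+1}\le C+\max\{x_i,Ci^{3/j}\}$ for large $i$. Hence
$$
\log M_N\le CN(\log N)^{3/j}\qquad\text{for all large }N=2^i+3 .
$$
In (5.7) we choose the largest such $N$ with $C(\log N)^{3/j}\le s/4$. This gives $\|w\|+\lambda\le\exp(-\exp(cs^{j/3}))$, where $c>0$ depends only on a lower bound for $A$.

The assumption of Step 2 holds for $j=1$ by (5.7). The conclusion for $j=1$ implies the assumption for $j=3$, and the conclusion for $j=3$ is the assertion. ∎

The constant $\gamma$ is uniform for $A\ge\frac12$. We next show that decay at this rate is impossible when $\mathcal H_z$ is close to being self-adjoint.

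**Lemma 10.** *If $|B|$ is smaller than an absolute constant, there is no flat solution.*

*Proof.* Consider a flat solution. The functions $\ell_n=2^{-1/2}L_n(y^2/4)e^{-y^2/8}$ form an orthonormal basis. They satisfy $|\ell_n|\le1$, and $|\nabla\ell_n|\lesssim n+1$ for $y\le1$. The three-term recurrence gives
$$
\mathcal H_z\ell_n=A(n+\tfrac12)\ell_n+\tfrac{iB}2\big((n+1)\ell_{n+1}+n\ell_{n-1}\big).
$$
Take $L=s^3$, which is admissible by Lemma 9. For $K\ge1$ and $c_1=c_*/2$, let
$$
N(s)=\min\{c_1e^s,Ke^{\gamma s/2}\},\qquad\nu_n=1-\tanh(n-N).
$$
Then $N_s\ge\gamma N/2$. With $w_n=\langle w,\ell_n\rangle$ and $u_n=\langle\chi w,\ell_n\rangle$, define
$$
\mathcal J=\|w\|^2-\sum_n\nu_n|u_n|^2,\qquad\mathcal E=\sum_n(1+|n-N|)|w_n|^2 .
$$
Note that $\|w\|_1^2\lesssim N\mathcal E$ and $|u_n-w_n|\lesssim e^{-L}\|w\|$.

We differentiate $\mathcal J$. In the derivative of $\|w\|^2$, the term with $V$ has a favourable sign. For $u_n$ we use
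$$
(\chi w)_s+(\mathcal H_z-\tfrac12)(\chi w)=-z\nabla\chi\cdot\nabla w-z\operatorname{div}(w\nabla\chi)+\chi_sw+\tau(W-zV)\chi w+F_0 .
$$
Apart from $F_0$, all error terms are $o(\mathcal E)$ as $s\to\infty$, uniformly in $K$. We check this in three groups.

- Splitting $w$ at the index $2N$ shows that $\|\nabla w\|_{L^2(y\le e^{-L})}\lesssim\mathcal E^{1/2}$. The Cauchy–Schwarz inequality gives $\sum\nu_n|u_n|\lesssim(\mathcal E\log N)^{1/2}$. So $\nabla\chi\cdot\nabla w$ contributes $O\big((\log N/L)^{1/2}\mathcal E\big)$, and $\log N\lesssim s$.
- The terms with $w\nabla\chi$, $\chi_s$ and $V\chi$ contribute $O(N^Ce^{-L/2}\mathcal E)$. So does the replacement of $u_n$ by $w_n$.
- Since all $M_k$ are finite, (3.5), (4.1) and (4.2) give $\tau|W|\lesssim\tau+\tau^2y^{\kappa/2-2}$. Also $\|\sum\nu_nu_n\ell_n\|_1^2\lesssim N\|w\|^2$. So the terms with $W$ contribute $O((\tau+\tau^2N)\mathcal E)$.

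The off-diagonal part of $\mathcal H_z$ contributes at most
$$
C|B|\sum_n(n+1)|\nu_{n+1}-\nu_n||w_n||w_{n+1}|\le C|B|\sum_n(n+1)\operatorname{sech}^2(n-N)|w_n|^2,
$$
with an absolute constant $C$. Let $\Gamma_s=2A(N+\frac12)-1$. We obtain
$$
\begin{aligned}\mathcal J_s+\Gamma_s\mathcal J\le{}&-\sum_n\Big[2A(n-N)\tanh(n-N)+\big(N_s-C|B|(n+1)\big)\operatorname{sech}^2(n-N)\Big]|w_n|^2\\&+o(\mathcal E)+C\|F_0\|\|w\| .\end{aligned}
$$
If $|B|$ is a sufficiently small multiple of $\gamma$, the bracket is at least $c(1+|n-N|)$. Hence
$$
(e^\Gamma\mathcal J)_s+ce^\Gamma\|w\|^2\le Ce^\Gamma\|F_0\|^2\qquad\text{for }s\ge s_0,
$$
where $s_0$ does not depend on $K$ and $\Gamma(s_0)=0$.

For fixed $K$, Lemma 9 gives $e^\Gamma\mathcal J\to0$. The integral of the right-hand side is bounded uniformly in $K$. Integrating and letting $K\to\infty$, we find
$$
\int^\infty\exp(Ac_1e^s)\|w\|^2ds<\infty .
$$
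Since $\|w\|^2=\tau^{-1}\int|\zeta\psi|^2e^{-Ar^2/4\tau}r\,dr$, this implies $\psi(r,T)=0$ for small $r$. So $P(\cdot,T)$ is constant near $0$, and Proposition 4 shows that $v(\cdot,T)=-\mathbf e_3$ there.

Thus $m(T)$ is a smooth map. Restarting the flow from it continues $m$ smoothly across $t=T$ away from the origin. By (F3), $v(\cdot,T)\equiv-\mathbf e_3$, which contradicts $b\ne-\mathbf e_3$. ∎

It remains to compare two solutions that are not flat. In the variable $P$, the $L^2$ metric has the density $\mu=r^3/\Lambda^4$, up to a constant factor. By (3.8) and Lemma 8, $\mu\approx r^3/(r+\lambda)^4$. In particular $\int_0^\rho\mu\,dr\approx s$, so constants have a large mass. This is the reason why a constant perturbation of $P$ persists.

For $R\ge\lambda$, let $\bar F$ be the $\mu$-mean of a function $F$ on $(0,R)$. Then
$$
\int_0^R|F-\bar F|^2\mu\,dr\lesssim R^2\int_0^R|F_r|^2\mu\,dr. \tag{5.11}
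$$
To see this, replace $\bar F$ by $F(\lambda)$. Then use Hardy's inequality on $(0,\lambda)$, and $|F(r)-F(\lambda)|^2\le r^2\int_\lambda^r|F_r|^2dr'/r'$ on $(\lambda,R)$.

The coefficients of the equation for a difference will be controlled by
$$
\mathcal V=\frac{|P||P_t|+|P_r|^2}{\Lambda^2}+\frac{r\lambda|P_r|+(|P|-2\lambda)_+^2}{\Lambda^4}.
$$

**Lemma 11.** *A solution that is not flat has the following properties as $t\to T$. The constants $c_n,C_n>0$ depend only on $n$ and $z$.*

(i) *We have $\frac14\le\Lambda/(r+\lambda)\le4$ on $(0,\delta)$, $|P|\le C_n\lambda(1+sr/\rho)$ on $(0,\rho)$, and*
$$
\Big(\int_{\rho/2}^\rho|P|^2\,\frac{dr}r\Big)^{1/2}=(c_n+o(1))s\lambda .
$$

(ii) *There is $\varepsilon(t)\ge0$ with $\int_{J(t)}\varepsilon=o(1)$ such that $\mathcal V\le\varepsilon$ on $[\rho,\delta]$ and, for all $F$,*
$$
\int_0^\rho\mathcal V|F|^2\mu\,dr\le\varepsilon(t)\int_0^\rho|F|^2\mu\,dr+o(1)\int_0^\rho|F_r|^2\mu\,dr .
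$$

*Proof.* The pointwise bounds in (i) follow from (3.8), (5.3) and Lemma 8. Integrating (5.4), and using (3.8) and (5.3) near $y=0$, we get
$$
P(\rho y,t)=\tfrac12\tau a\Big(\int_0^yL_n(x^2/4z)\,x\,dx+o(1)\Big).
$$
Together with (5.5), this proves (i).

By (4.1) and Lemma 8, $\mathcal V\lesssim(r+\lambda)^{\kappa/2-2}$. Let $r_1=\lambda^{1-\kappa/8}=o(\rho)$, so that $\int_0^{r_1}\mu\,dr\approx s$. On $(0,r_1)$ we split $F$ into its mean and the rest, and apply (5.11). We do the same on dyadic subintervals of $(r_1,\rho)$. The resulting coefficient of $\int|F_r|^2\mu$ is $O(\lambda^{\kappa/4}+\rho^{\kappa/2})$. The inequalities in (ii) thus hold with
$$
\varepsilon=C\Big(\frac1s\int_0^{r_1}\mathcal V\mu\,dr+\int_{r_1}^\rho\mathcal V\mu\,dr+\tau^{\kappa/4-1}\Big).
$$

To integrate $\varepsilon$ in time, note that
$$
\mathcal V\lesssim|f||\Theta|+(1+|f|^2)|\psi|^2+\lambda|\psi|/\Lambda^2+1_{r\ge\lambda}I(r)^2/r^2,\qquad|f|\lesssim\lambda/r+I(r).
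$$
By (3.9), $I(r)\lesssim r\sqrt s\,D(\rho)$ for $r\le\rho$. Using (3.9) once more, we obtain
$$
\int_0^{r_1}\mathcal V\mu\,dr\lesssim\frac{D(r_1)}\lambda+s^2D(\rho)^2,\qquad\int_{r_1}^\rho\mathcal V\mu\,dr\lesssim\sqrt s\,\lambda^{\kappa/4}\,\frac{D(\rho)}\lambda+s^2D(\rho)^2 .
$$
By (5.3) and (5.5), the integrals over $J(t)$ of $D(r_1)/\lambda$, $D(\rho)/\lambda$ and $s^2D(\rho)^2$ are $o(s)$, $O(s)$ and $o(1)$, respectively. ∎

We sort these solutions into countably many uniform classes. Let $\varepsilon_*>0$ depend only on $n$ and $z$; it is fixed in the next proof. For an integer $j\ge2$, the class $\mathcal C(n,j)$ consists of all solutions with index $n$ and $T\ge1/j$ that satisfy the following for $\delta=1/j$ and all $\tau\le j^{-3}$:

- $\tau^{n+2}\le\lambda\le\tau^{3/4}$ and $\|m(t)\|_{C^2(\{r\ge\delta/4\})}\le j^3$;
- Lemma 11 holds with every $o(1)$ bounded by $\varepsilon_*$.

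Every solution that is not flat belongs to one of these classes.

Let $m,\tilde m\in\mathcal C(n,j)$, and translate $\tilde m$ in time so that both blow up at $T$. With $K^2=32/A$ and the density $\mu$ of $m$, set
$$
F=\tilde P-P,\qquad\omega_0=\Big(1+\frac{r^2}{K^2\tau}\Big)^{-1},\qquad\omega=\zeta^2\omega_0,\qquad c=\frac{\int F\mu\omega\,dr}{\int\mu\omega\,dr}.
$$
Let $\zeta_1$ be a cutoff that equals $0$ for $r\le\delta/4$ and $1$ for $r\ge\delta/2$. For a constant $\eta_1>0$, define
$$
X=\eta_1s|c|^2,\qquad Y=\int|F-c|^2\mu\omega\,dr+\tau\,\|\zeta_1(\tilde m-m)\|_{L^2}^2 .
$$
So $X$ measures the difference of the bubble parameters, and $Y$ measures everything else.

**Proposition 12.** *There are $\eta_1,\varepsilon_*>0$ depending only on $n$ and $z$, and $\tau_*>0$ depending also on $j$, such that $X\le2Y$ at every time at which $\tau\le\tau_*$ and $\frac23\le\tilde\lambda/\lambda\le\frac32$.*

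*Proof.* Hidden constants now depend only on $n$ and $z$, while $C_j$ may depend on $j$.

*Step 1: differential inequalities.* Suppose that $\frac12\le\tilde\lambda/\lambda\le2$. Then $\tilde\Lambda\approx\Lambda$. We subtract the two equations (3.7) and use
$$
\mu_r/\mu=3/r-4r/\Lambda^2+O(|P_r|/\Lambda).
$$
With $\mathcal U=\mathcal V+\tilde{\mathcal V}$, this gives
$$
F_t=z\mu^{-1}(\mu F_r)_r+\mathcal R,\qquad|\mathcal R|\lesssim\mathcal U^{1/2}|F_r|+\mathcal U|F|,\qquad|\mu_t|\lesssim\mathcal U\mu .
$$
The mixed coefficient $r|P||\tilde P_r|/\Lambda^4$ is bounded by a multiple of $\mathcal U$ because $|P|\le2\lambda+(|P|-2\lambda)_+$.

Put $g=F-c$ and $H=\int|F_r|^2\mu\omega$. By Lemma 11(ii),
$$
\int\mathcal U(|g|^2+|c|^2)\mu\omega\lesssim(\varepsilon+\tilde\varepsilon)(Y+s|c|^2)+\varepsilon_*H. \tag{5.12}
$$
The weight satisfies
$$
\partial_t\omega_0=-\frac{(1-\omega_0)\omega_0}\tau,\qquad|\partial_r\omega_0|^2\le\frac{4(1-\omega_0)\omega_0^2}{K^2\tau}.
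$$
Since $g$ has mean zero, $c'$ does not enter the derivative of $\int|g|^2\mu\omega$. By the choice of $K$,
$$
\frac d{dt}\int|g|^2\mu\omega+AH+\frac1{2\tau}\int|g|^2(1-\omega_0)\mu\omega\le C\int\mathcal U(|g|^2+|c|^2)\mu\omega+C_j\tau\int_{\delta/2}^\delta|g|^2 .
$$
We apply (5.11) on $(0,K\rho)$, and use the zero mean of $g$ and $\int_{K\rho}^\delta\mu\omega\lesssim1$. This shows
$$
\int|g|^2\mu\omega\lesssim\tau H+\int|g|^2(1-\omega_0)\mu\omega .
$$

In the outer region, both solutions are bounded in $C^2$. The $L^2$ estimate for (2.1) gives
$$
\frac d{dt}\|\zeta_1(\tilde m-m)\|^2\le C_j\|\tilde m-m\|^2_{L^2(\{r\ge\delta/4\})}\le C_j\big(Y/\tau+|c|^2\big).
$$
For the mean, we have
$$
c'\int\mu\omega=-z\int F_r\omega_r\mu+\int\mathcal R\mu\omega+\int g(\mu\omega)_t ,
$$
and therefore
$$
s|c'|\lesssim(H/\tau)^{1/2}+Y^{1/2}/\tau+\int\big(\mathcal U^{1/2}|F_r|+\mathcal U|c|+\mathcal U|g|\big)\mu\omega .
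$$

We combine these estimates with (5.12). For small $\varepsilon_*$, there is $\kappa_0\in(0,1)$, independent of $\eta_1$ and $\varepsilon_*$, such that
$$
Y'+\frac A2H+\frac{\kappa_0}\tau Y\le\hat\varepsilon(X+Y),\qquad|X'|\le\frac A2H+\hat\varepsilon(X+Y). \tag{5.13}
$$
Here $\hat\varepsilon=C(\eta_1)\big(\varepsilon+\tilde\varepsilon+s^{-1/2}\tau^{-1}+C_j\big)$. Once $\eta_1$ is fixed, we choose $\varepsilon_*$ and $\tau_*$ so small that $\int_{J(t)}\hat\varepsilon\le\iota:=\kappa_0/24$.

*Step 2: the scales stay comparable.* Suppose in addition that $Y\le3X$. By Lemma 11(i), the $\mu$-mean $\bar F$ of $F$ on $(0,\rho)$ is $O(\lambda)$. Also $|\bar F-c|^2\lesssim Y/s\le3\eta_1|c|^2$. We fix $\eta_1$ so small that this implies $|c|\le2|\bar F|$. Then
$$
X+Y\lesssim s\lambda^2\le se^{-3s/2}. \tag{5.14}
$$
In particular, $\int_{\rho/2}^\rho|F|^2dr/r\lesssim s\lambda^2$. The corresponding integrals of $|P|^2$ and $|\tilde P|^2$ are larger by a factor of order $s$. For small $\varepsilon_*$ and $\tau_*$, Lemma 11(i) thus gives $\frac23\le\tilde\lambda/\lambda\le\frac32$.

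*Step 3: the invariant cone.* Suppose that the assertion fails at time $t$. The values at that time satisfy $X_0\ge2Y_0$ and $X_0>0$. As long as $\frac12\le\tilde\lambda/\lambda\le2$ on $J(t)$, (5.13) gives $X+Y\le2X_0$. It then gives
$$
Y\le(\tfrac12+2\iota)X_0,\qquad X-Y\ge(\tfrac12-4\iota)X_0+\kappa_0\int_t Y\,\frac{dt'}{\tau'}\ge\frac{X_0}3 ,
$$
where the integral runs up to the current time. So $Y\le3X$. By Step 2 and continuity, these bounds hold on all of $J(t)$.

Let $X_1,Y_1$ be the values at the end of $J(t)$. By (5.13), $Y\ge Y_1-2\iota X_0$ on $J(t)$. Hence
$$
X_1\ge(1+\kappa_0)Y_1+(\tfrac12-6\iota)X_0\ge2Y_1,\qquad X_1\ge X_0/3 .
$$
The argument can now be repeated. After $k$ intervals we have $X\ge3^{-k}X_0$. Since $3<e^{3/2}$, this contradicts (5.14). ∎

*Proof of Theorem 6.* Part (a) follows from Proposition 4, Lemma 8 and Lemma 9, because $\|\nabla m\|_\infty\ge1/\lambda$. The set $\mathcal B_{\exp}$ corresponds exactly to the flat solutions. Part (c) follows from (b), Lemma 10 and Baire's theorem.

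To prove (b), fix $m\in\mathcal C(n,j)$ with datum $m^0$, and a time $t_1=T-\tau_1$ with $\tau_1\le\tau_*$ small. Let $\mathcal L$ be the derivative at $m^0$ of the solution map at time $t_1$.

We first show that $\mathcal L$ has dense range in the equivariant $L^2$ tangent fields along $m(t_1)$. In the frame with $S(1,t)=0$, the linearized equation is
$$
\xi_t=-z\mathcal A\xi+\mathcal M(t)\xi .
$$
Here $\mathcal A=-\Delta+r^{-2}$ carries the Dirichlet condition. By (F1), $\mathcal M$ is a real-linear multiplication operator whose norm lies in $L^2(0,t_1)$. After time reversal, the adjoint equation has the same form with $\bar z$ in place of $z$. For its solutions, the quotient $\mathcal N=\langle\mathcal A\xi,\xi\rangle/\|\xi\|^2$ obeys
$$
\mathcal N'\|\xi\|^2\le-2A\|(\mathcal A-\mathcal N)\xi\|^2+2\|\mathcal M\|\|\xi\|\|(\mathcal A-\mathcal N)\xi\|\le\frac{\|\mathcal M\|^2}{2A}\|\xi\|^2 .
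$$
So a nonzero adjoint solution cannot vanish in finite time, and the range of $\mathcal L$ is dense.

For a tangent field $\xi$ along $m(t_1)$, define quadratic forms $X^0(\xi)$ and $Y^0(\xi)$ by replacing $\tilde m-m$ with $\xi$, and $F$ with $r\,df(\xi)$. They are bounded on $L^2$, since $|r\,df(\xi)|^2\mu=r|\xi|^2/4$.

Let $\zeta_2$ be a cutoff that equals $1$ for $r\le\delta/8$ and $0$ for $r\ge\delta/4$. Consider the real two-dimensional space of fields with $r\,df(\xi)=p\,\zeta_2$, $p\in\mathbb C$. On this space, $X^0\approx s|p|^2$ and $Y^0\le C_j\tau_1|p|^2$. By density, the model space of the chart at $m^0$ contains a plane $\mathcal Z$ such that
$$
X^0(\mathcal L\xi)>8Y^0(\mathcal L\xi)\qquad\text{for all }\xi\in\mathcal Z\setminus\{0\}. \tag{5.15}
$$
Let $\mathcal Y$ be a closed complement of $\mathcal Z$.

Now take two members of $\mathcal C(n,j)$ whose data and blow-up times are close to $(m^0,T)$. Let $\xi_{\mathcal Y}+\xi_{\mathcal Z}$ be the difference of their data in the chart, and let $\Delta T$ be the difference of their blow-up times. Evaluate each solution at time $\tau_1$ before its own blow-up. By (F1), the difference of the two resulting maps is
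$$
\mathcal L\xi_{\mathcal Z}+O(\|\xi_{\mathcal Y}\|+|\Delta T|)+o(\|\xi_{\mathcal Z}\|)\qquad\text{in }C^1(\overline{\mathbb D}).
$$
By Lemma 8, $\lambda$ is continuous and $P\in C[0,\delta]$ is continuously differentiable as a function of the map near $m(t_1)$. So Proposition 12 applies. Moreover, $\sqrt X$ and $\sqrt Y$ equal $\sqrt{X^0(\mathcal L\xi_{\mathcal Z})}$ and $\sqrt{Y^0(\mathcal L\xi_{\mathcal Z})}$ up to errors of the displayed size. With (5.15), we conclude
$$
\|\xi_{\mathcal Z}\|\lesssim\|\xi_{\mathcal Y}\|+|\Delta T| .
$$

Near $(m^0,T)$, the $\mathcal Z$-component of a datum in $\mathcal C(n,j)$ is thus a Lipschitz function of its $\mathcal Y$-component and its blow-up time. This function extends to a Lipschitz map on $\mathcal Y\times\mathbb R$. Since $\mathcal X\times\mathbb R$ is separable, countably many such neighbourhoods cover the pairs $(m^0,T)$ of each class. There are countably many classes, so $\mathcal B_{\rm pol}$ satisfies Definition 1. ∎

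**Remark.** We close with the scope of Theorem 6.

1. Large damping is used only in Lemma 10, and we have not computed $\alpha_0$. For $\alpha<\alpha_0$, we do not know whether $\mathcal B_{\exp}$ is empty or meagre. This is the only missing step towards generic regularity for every damping.
2. In the range of part (c), a computed singularity that persists under all small perturbations in $\mathcal X$ cannot reflect the exact dynamics. The theorem does not decide the particular benchmark of [1, 2], which is posed on a square with Neumann conditions. Generic regularity without symmetry also remains open.
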